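\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem*{corD}{Corollary~D}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rbar}{\overline{\R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rexp}{\operatorname{rexp}}
\newcommand{\Der}{\operatorname{Der}}
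\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Reducts of Real Exponential Fields]{The Exponential Torus and the Reducts of Real Exponential Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of van den Dries and Miller that no structure lies strictly between $\R_{\an}^{\R}$ and $\R_{\an,\exp}$. More generally, we determine all structures between $\R_{\an}$ and $\R_{\an,\exp}$, and all structures between the real field and the real exponential field. The main tool is an infinitesimal version of the exponential torus of the field of transseries.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
A {\it structure\/} is a collection $\cS$ of subsets of the spaces $\R^m$ that contains the semialgebraic sets and is closed under boolean operations, cartesian products, and coordinate projections. Its members, and the maps whose graphs are members, are said to be {\it $\cS$-definable}. We write $(\cS,f,\dots)$ for the structure generated by $\cS$ and the graphs of the functions $f,\dots$. The smallest structure is that of the real field, denoted by $\Rbar$. Adjoining to it all restricted analytic functions gives the structure $\R_{\an}$ of globally subanalytic sets, and adjoining the exponential function gives
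$$\R_{\exp}\ :=\ (\Rbar,\exp),\qquad \R_{\an,\exp}\ :=\ (\R_{\an},\exp).$$
These structures are {\it o-minimal\/}: their subsets of $\R$ are the finite unions of points and intervals \cite{W96,DM94,DMM}. Between $\R_{\an}$ and $\R_{\an,\exp}$ lie the structures
$$\R_{\an}^K\ :=\ \big(\R_{\an},(x^r)_{r\in K}\big)\qquad(\text{$K$ a subfield of $\R$})$$
of Miller \cite{M94b}, where $x^r$ is the power function on $\R^{>}$. They are {\it polynomially bounded}, meaning that each definable function $\R\to\R$ has at most polynomial growth at~$+\infty$.

Van den Dries and Miller \cite{DM96} conjectured in 1996 that no structure lies strictly between $\R_{\an}^{\R}$ and $\R_{\an,\exp}$. Soufflet \cite{Sou} and F.-V.~and S.~Kuhlmann \cite{KK} showed that such a structure would have the same subsets of $\R^2$ as $\R_{\an}^{\R}$. To our knowledge this is the best result so far; see Randriambololona \cite{Ran} for the difficulty of passing from germs of one variable to arbitrary definable sets.

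Put $\rexp:=\exp|_{[0,1]}$, and call a function {\it basic\/} if it is one of
$$\exp,\qquad \rexp,\qquad x^r,\qquad x^r|_{[1,2]}\qquad(r\in\R).$$
Our main result, obtained in Section~\ref{sec:main}, is the following:

\begin{theoremA}
Let $\cR$ be $\Rbar$, or a polynomially bounded o-minimal structure in which $\rexp$ is definable. Then every structure $\cS$ with $\cR\subseteq\cS\subseteq(\cR,\exp)$ is generated over $\cR$ by the basic functions that are $\cS$-definable.
\end{theoremA}

\noindent
Taking $\cR=\R_{\an}$ proves the conjecture, in a stronger form:

\begin{corB}
The structures $\cS$ with $\R_{\an}\subseteq\cS\subsetneq\R_{\an,\exp}$ are exactly the $\R_{\an}^K$ with $K$ a subfield of $\R$. In particular, if a set $X$ is definable in $\R_{\an,\exp}$ but not in~$\R_{\an}^{\R}$, then $\exp$ is definable in $(\R_{\an},X)$.
\end{corB}

\noindent
Taking $\cR=\Rbar$ gives all reducts of the real exponential field that retain the field structure. For subfields $K\subseteq k$ of $\R$, set
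$$\R^{k,K}\ :=\ \big(\Rbar,(x^r|_{[1,2]})_{r\in k},(x^r)_{r\in K}\big),\qquad \R_{\rexp}^K\ :=\ \big(\Rbar,\rexp,(x^r)_{r\in K}\big).$$

\begin{corC}
The structures properly contained in $\R_{\exp}$ are exactly the $\R^{k,K}$ and the $\R_{\rexp}^K$, and there are no repetitions in this list.
\end{corC}

\noindent
By \cite{Ran}, $\R_{\an,\exp}$ has infinitely many maximal polynomially bounded reducts. For $\R_{\exp}$ there is only one:

\begin{corD}
Let $\cP$ be a polynomially bounded o-minimal structure, and let $K$ be the field of $r\in\R$ such that $x^r$ is $\cP$-definable. Then $\cP\cap\R_{\exp}\subseteq\R_{\rexp}^K$. In particular, $\R_{\rexp}^{\R}$ is the largest polynomially bounded structure contained in $\R_{\exp}$, and $\R_{\an}\cap\R_{\exp}=(\Rbar,\rexp)$.
\end{corD}

\noindent
The idea of the proof comes from Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH}. They show that each additive map $\alpha\colon\T\to\R$ vanishing on the bounded transseries determines a unique strongly additive automorphism $\sigma$ of the differential field $\T$ of transseries that fixes $x$ and satisfies
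$$\sigma(\ex^f)\ =\ \ex^{\alpha(f)+\sigma(f)}\qquad(f\in\T).$$
Following Martinet and Ramis \cite{MR} they call the group of these automorphisms the {\it exponential torus}, and they obtain definably closed subfields of $\T$ as fixed fields of its subgroups. Functions of several variables force us to work in an arbitrary finitely generated elementary extension $L$ of $(\cR,\exp)$. There we use the linearization
$$\delta(\ex^f)\ =\ \ex^f\big(\alpha(f)+\delta(f)\big)\qquad(f\in L)$$
of the rule above, with $\delta$ a derivation vanishing on the generators of $L$ and $\alpha$ real-valued. We call such a $\delta$ a {\it twist}. For {\it every\/} intermediate structure $\cS$, the $\cS$-definable closure of the generators turns out to be the fixed field of the twists compatible with~$\cS$ (Theorem~\ref{thm:galois}). We then show that these twists depend only on the basic functions in $\cS$.

Several ingredients are adapted from other sources. Derivations and Ax's theorem were applied to questions of definability by Bianconi \cite{Bia}, Wilkie \cite{W08}, and Jones, Kirby, and Servi \cite{JKS}. The derivations of Section~\ref{sec:der} are those of Fornasiero and Kaplan \cite{FK}, and the proof of Lemma~\ref{lem:ax} is an argument of Ax \cite{Ax}. Lemma~\ref{lem:local} imitates the classical construction of the algebraic group generated by an irreducible variety, and Lemma~\ref{lem:infinity} is in the spirit of the theory of logarithmic limit sets.

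\subsection*{Organization}
Section~\ref{sec:omin} collects the facts about o-minimal structures that we need, and Section~\ref{sec:der} those about derivations. Section~\ref{sec:torus} introduces twists and proves the Galois correspondence. Section~\ref{sec:rel} analyzes the linear relations that constrain the twists of a given structure. Theorem~A is proved in Section~\ref{sec:main}, and Corollaries~B, C, and~D in Section~\ref{sec:lattices}.

\subsection*{Notations and terminology}
Real parameters are always allowed in definitions. For tuples we apply $\exp$, $\log$, and derivations coordinatewise, and $c\cdot x:=\sum_i c_ix_i$. The partial derivatives of a $C^1$-map $f$ are $D_jf$, and its Jacobian matrix is $Df$. If $f$ is $\cS$-definable, then so are the $D_jf$. We use $C^2$-cell decomposition and definable choice for o-minimal structures freely; see \cite{vdD}.

\section{O-Minimal Structures}\label{sec:omin}

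\noindent
In this section $\cE$ is an o-minimal structure, and $\cB$, $\cS$ are structures contained in $\cE$; they are then o-minimal as well.

\subsection*{Growth}
The $r\in\R$ for which $x^r$ is $\cS$-definable form a subfield of $\R$, the {\it field of exponents\/} of $\cS$. We need Miller's growth dichotomy \cite{M94a}:

\begin{prop}[Miller]\label{prop:miller}
If $\exp$ is not $\cS$-definable, then $\cS$ is polynomially bounded, and for each $\cS$-definable $f\colon[1,\infty)\to\R$ that is not eventually zero there are $C\in\R^\times$ and $r$ in the field of exponents of $\cS$ with $f(t)\sim Ct^r$ as $t\to+\infty$.
\end{prop}

\noindent
The domains chosen for the restricted basic functions play no role:

\begin{lemma}\label{lem:spread}
Let $g\colon\R^{>}\to\R$ be $\log$ or a power function. If the restriction of~$g$ to some interval $[1,1+\varepsilon]$ with $\varepsilon>0$ is $\cS$-definable, then so is its restriction to any compact subinterval of $\R^{>}$.
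\end{lemma}
\begin{proof}
Use $\log s=N\log(s^{1/N})$ and $s^r=\big((s^{1/N})^r\big){}^N$, with $N$ a large positive integer for $s\geq1$ and a large negative integer for $s\leq 1$.
\end{proof}

\noindent
Thus the $r$ for which $x^r|_{[1,2]}$ is $\cS$-definable form a subfield of $\R$, since we can take products, quotients, composites, and inverses of such functions. This subfield is $\R$ if $\rexp$ is $\cS$-definable.

\subsection*{Independent tuples}
We view $\cE$ as a first-order structure with a symbol for each of its members. Let $L$ be an elementary extension of $\cE$. An $\cE$-definable set $X\subseteq\R^m$ extends to $X_L\subseteq L^m$, and $\cE$-definable maps extend likewise. For $A\subseteq L$ put
$$\cS\gen{A}\ :=\ \big\{f(u):\ \text{$f\colon\R^m\to\R$ is $\cS$-definable, $u\in A^m$, $m\geq 0$}\big\}.$$
This is the definable closure of $\R\cup A$ with respect to $\cS$. In particular $\cS\gen{\emptyset}=\R$, and $\cE\gen{A}$ is an elementary substructure of $L$. The operation $A\mapsto\cS\gen{A}$ is a pregeometry, which gives the notions of {\it $\cS$-independence\/} and {\it $\cS$-basis}. A tuple $u\in L^m$ is $\cS$-independent iff $u\notin X_L$ for all $\cS$-definable $X\subseteq\R^m$ with empty interior.

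By cell decomposition, any $z\in L^q$ can be written as $z=\varphi(u)$, where $u\in L^m$ is $\cS$-independent and $\varphi\colon U\to\R^q$ is an $\cS$-definable $C^2$-map on an open cell $U$ with $u\in U_L$. We call this an {\it $\cS$-parametrization\/} of $z$. The entries of $u$ can be taken from any given $\cS$-basis of $L$. If $X\subseteq\R^m$ is $\cS$-definable and $u\in X_L$, then we can {\it shrink\/}~$U$ to arrange $U\subseteq X$.

\begin{lemma}\label{lem:criterion}
Suppose $\cB\subseteq\cS$, and $\cS\gen{a}=\cB\gen{a}$ for every finite $\cE$-independent tuple~$a$ in every elementary extension of $\cE$. Then $\cS=\cB$.
\end{lemma}
\begin{proof}
We show by induction on $n$ that every $\cS$-definable $f\colon\R^n\to\R$ is $\cB$-definable. This is clear for $n=0$, so let $n\geq1$. By the inductive hypothesis, which applies also to characteristic functions, all $\cS$-definable cells in $\R^n$ are $\cB$-definable. Hence so are all $\cS$-definable subsets of $\R^n$.

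We claim that there are $\cB$-definable $g_1,\dots,g_N\colon\R^n\to\R$ such that
$$X\ :=\ \big\{s\in\R^n:\ f(s)\neq g_i(s)\text{ for }i=1,\dots,N\big\}$$
has empty interior. Suppose not. A finite union of $\cE$-definable sets with empty interior has empty interior, so compactness gives an $\cE$-independent $n$-tuple $a$ in an elementary extension of $\cE$ with $f(a)\neq g(a)$ for all $\cB$-definable $g$. Then $f(a)\in\cS\gen{a}\setminus\cB\gen{a}$, a contradiction.

The sets $\{f=g_i\}$ are $\cB$-definable, and hence so is the restriction of $f$ to each of them. The set $X$ is a finite union of non-open cells. On each of these some coordinate projection $\pi\colon\R^n\to\R^m$ with $m<n$ is injective, so that there $f=h\circ\pi$ with $\cS$-definable $h\colon\R^m\to\R$. By the inductive hypothesis $h$ is $\cB$-definable. Thus $f$ is $\cB$-definable.
\end{proof}

\subsection*{Admissible structures}
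Call a structure $\cR$ {\it admissible\/} if $(\cR,\exp)$ is o-minimal and every $(\cR,\exp)$-definable subset of $\R^m$ has the form
$$\big\{s\in\R^m:\ (s,x,\ex^x)\in Y\text{ for some }x\in\R^p\big\}$$
for some $p$ and some $\cR$-definable $Y\subseteq\R^{m+2p}$.

\begin{prop}\label{prop:adm}
The structure $\Rbar$ is admissible, and so is every polynomially bounded o-minimal structure $\cR$ in which $\rexp$ is definable.
\end{prop}
\begin{proof}
Wilkie \cite{W96} proved that $\R_{\exp}$ is o-minimal and model complete. For $\cR$ as in the statement, van den Dries and Speissegger \cite[Theorem~B]{DS} proved that $(\cR,\exp)$ is o-minimal and eliminates quantifiers in the language with symbols for the $\cR$-definable functions and for $\exp$ and $\log$, where $\log t:=0$ for $t\leq0$. (For $\cR=\R_{\an}$ see also \cite{DMM}.) So in both cases every definable set has an existential definition. Now introduce a new existentially quantified variable for the argument of each occurrence of $\exp$ and for the value of each occurrence of $\log$.
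\end{proof}

\section{Derivations}\label{sec:der}

\noindent
In this section $\cE$ is an o-minimal structure, $L$ is an elementary extension of $\cE$, and $\cS\subseteq\cE$. An {\it $\cS$-derivation\/} on $L$ is a map $\delta\colon L\to L$ such that
\begin{equation}\label{eq:chain}
\delta\big(f(u)\big)\ =\ \sum_j D_jf(u)\,\delta(u_j)
\end{equation}
for every $\cS$-definable $C^1$-function $f$ on an open set $U\subseteq\R^m$ and every $u\in U_L$. Such a $\delta$ is a derivation of the field $L$ vanishing on $\R$. The $\cS$-derivations form a vector space $\Der_{\cS}$ over $L$, and $\cB\subseteq\cS$ gives $\Der_{\cB}\supseteq\Der_{\cS}$. The next lemma is known (see~\cite{FK}); we include the short proof.

\begin{lemma}\label{lem:der}
Let $B$ be an $\cS$-basis of $L$. Every map $B\to L$ extends uniquely to an $\cS$-derivation. If $\delta,\varepsilon\in\Der_{\cS}$, then $[\delta,\varepsilon]:=\delta\varepsilon-\varepsilon\delta\in\Der_{\cS}$.
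\end{lemma}
\begin{proof}
Given $b\in L$, take an $\cS$-parametrization $b=f(u)$ with $u$ from $B$, and define $\delta(b)$ by \eqref{eq:chain}. Two such parametrizations can be assumed to use the same $u$, and then they agree after shrinking their domains. So $\delta$ is well defined, and it is an $\cS$-derivation by the Chain Rule. Uniqueness is clear. For $\delta,\varepsilon\in\Der_{\cS}$ and $b=f(u)$ as above,
$$\delta\varepsilon(b)\ =\ \sum_{i,j}D_iD_jf(u)\,\delta(u_i)\varepsilon(u_j)+\sum_jD_jf(u)\,\delta\varepsilon(u_j).$$
The first sum is symmetric in $\delta$, $\varepsilon$, so $[\delta,\varepsilon](b)=\sum_jD_jf(u)\,[\delta,\varepsilon](u_j)$. Hence $[\delta,\varepsilon]$ is the $\cS$-derivation extending its restriction to $B$.
\end{proof}

\subsection*{Differentials}
For $b\in L$ let $db\colon\Der_{\cS}\to L$ be the linear form $\delta\mapsto\delta(b)$, and let $\Omega_{\cS}$ be the $L$-linear span of these forms. If $B$ is an $\cS$-basis of $L$, then by Lemma~\ref{lem:der} the $db$ with $b\in B$ are a basis of $\Omega_{\cS}$. Hence every $L$-linear map $\Omega_{\cS}\to L$ is evaluation at a unique $\delta\in\Der_{\cS}$.

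\begin{cor}\label{cor:span}
Let $A\subseteq L$ and $b\in L$. Then $b\in\cS\gen{A}$ iff $db$ lies in the $L$-linear span of $\{da:a\in A\}$ in $\Omega_{\cS}$.
\end{cor}
\begin{proof}
Let $A_0$ be a maximal $\cS$-independent subset of $A$. By \eqref{eq:chain}, the differential of any element of $\cS\gen{A}=\cS\gen{A_0}$ lies in the span of the $da$ with $a\in A_0$. If $b\notin\cS\gen{A}$, then $A_0\cup\{b\}$ is part of an $\cS$-basis of $L$, so $db$ is not in that span.
\end{proof}

\subsection*{The defect of a derivation}
Suppose $\exp$ is $\cE$-definable. The {\it defect\/} of a derivation $\delta$ on $L$ is the additive map
$$\alpha_\delta\ \colon\ L\to L,\qquad \alpha_\delta(x)\ :=\ \frac{\delta(\ex^x)}{\ex^x}-\delta(x).$$
It depends $L$-linearly on $\delta$, and it is zero if $\delta\in\Der_{\cE}$.

\begin{lemma}\label{lem:bracket}
If $\partial\in\Der_{\cE}$ and $\delta$ is a derivation on $L$, then $\alpha_{[\partial,\delta]}=\partial\circ\alpha_\delta$.
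\end{lemma}
\begin{proof}
Let $x\in L$ and $y:=\ex^x$. The Quotient Rule gives
$$\partial\big(\delta(y)/y\big)-\delta\big(\partial(y)/y\big)\ =\ [\partial,\delta](y)/y.$$
Since $\partial(y)/y=\partial(x)$, we get $\partial\big(\alpha_\delta(x)\big)=[\partial,\delta](y)/y+\delta\partial(x)-\partial\delta(x)=\alpha_{[\partial,\delta]}(x)$.
\end{proof}

\section{The Infinitesimal Exponential Torus}\label{sec:torus}

\noindent
{\it In this section and the next, $\cR$ is an admissible structure, $\cE:=(\cR,\exp)$, and $\cB$,~$\cS$ are structures between $\cR$ and $\cE$. We fix an $\cE$-independent tuple $a=(a_1,\dots,a_n)$ in an elementary extension of $\cE$, and put $L:=\cE\gen{a}$.}

\medskip\noindent
Let $\partial_1,\dots,\partial_n$ be the $\cE$-derivations on $L$ with $\partial_j(a_j)=1$ and $\partial_j(a_i)=0$ for $i\neq j$. They are a basis of $\Der_{\cE}$, so their common kernel is $\cE\gen{\emptyset}=\R$, by Corollary~\ref{cor:span}. They also belong to $\Der_{\cS}$.

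\subsection*{Twists}
Admissibility is used only in the following uniqueness statement.

\begin{lemma}\label{lem:unique}
If $\delta\in\Der_{\cR}$, $\delta(a)=0$, and $\alpha_\delta=0$, then $\delta=0$.
\end{lemma}
\begin{proof}
Let $b\in L$, so $b=f(a)$ with $\cE$-definable $f\colon\R^n\to\R$. Take an $\cR$-definable set $Y\subseteq\R^n\times\R\times\R^p\times(\R^{>})^p$ such that for all $(s,t)\in\R^n\times\R$,
$$t=f(s)\quad\Longleftrightarrow\quad(s,t,x,\ex^x)\in Y\text{ for some }x\in\R^p.$$
This gives $x\in L^p$ with $(a,b,x,\ex^x)\in Y_L$. Take an $\cR$-parametrization
$$(a,b,x,\ex^x)\ =\ \varphi(u),\qquad \varphi=(\sigma,\tau,\xi,\eta)\colon U\to Y,$$
and consider the $C^2$-map $F:=(\sigma,\log\eta-\xi)\colon U\to\R^{n+p}$. The matrix $DF$ is $\cR$-definable, since $D_j\log\eta_i=D_j\eta_i/\eta_i$. So after shrinking $U$ its rank is constant.

Put $Z:=\{w\in U:\eta(w)=\ex^{\xi(w)}\}$ and let $w\in Z$. By the Rank Theorem, the fiber of $F$ through $w$ is a submanifold of $U$ with tangent space $\ker DF(w)$ at $w$. This fiber is contained in $Z$, where $\tau=f\circ\sigma$, and $\sigma$ is constant on it. Hence $\tau$ is constant on it, and thus
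$$\ker DF(w)\ \subseteq\ \ker D\tau(w)\qquad\text{for all $w\in Z$}.$$
This is a first-order property of $\cE$, so it holds also for the point $u$ of $Z_L$. By \eqref{eq:chain},
$$DF(u)\,\delta(u)\ =\ \big(\delta(a),\alpha_\delta(x_1),\dots,\alpha_\delta(x_p)\big)\ =\ 0.$$
Therefore $\delta(b)=D\tau(u)\,\delta(u)=0$.
\end{proof}

\noindent
An {\it $\cS$-twist\/} is an $\cS$-derivation $\delta$ on $L$ such that $\delta(a)=0$ and $\alpha_\delta(L)\subseteq\R$.

\begin{remark}
Let $\delta\in\Der_{\cS}$ and $\delta(a)=0$. Then $[\partial_j,\delta]$ vanishes on $a$ and has defect $\partial_j\circ\alpha_\delta$. So by Lemma~\ref{lem:unique}, $\delta$ is a twist iff it commutes with $\partial_1,\dots,\partial_n$. Thus twists are infinitesimal automorphisms of the partial differential field $(L,\partial_1,\dots,\partial_n)$.
\end{remark}

\subsection*{A basis for the differentials}
For $x\in L$ put
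$$\theta(x)\ :=\ \frac{d(\ex^x)}{\ex^x}-dx\ \in\ \Omega_{\cS},\qquad\text{so}\quad\theta(x)(\delta)\ =\ \alpha_\delta(x)\ \text{ for }\delta\in\Der_{\cS}.$$
Let $\Theta_{\cS}$ be the {\it real\/} linear span of $\theta(L)$ in $\Omega_{\cS}$.

\begin{lemma}\label{lem:ax}
Elements of $\Theta_{\cS}$ that are linearly independent over $\R$ are linearly independent over $L$.
\end{lemma}
\begin{proof}
Otherwise, take $\R$-linearly independent $\omega_1,\dots,\omega_m\in\Theta_{\cS}$ with $m$ minimal such that $\sum_ig_i\omega_i=0$ for certain $g_1,\dots,g_m\in L$ with $g_1=1$. Let $\delta\in\Der_{\cS}$ and $1\leq j\leq n$. Then $[\partial_j,\delta]\in\Der_{\cS}$ by Lemma~\ref{lem:der}. Since $\partial_j$ is $\R$-linear, Lemma~\ref{lem:bracket} gives $\partial_j\big(\omega_i(\delta)\big)=\omega_i\big([\partial_j,\delta]\big)$. Applying $\partial_j$ to $\sum_ig_i\omega_i(\delta)=0$ therefore yields
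$$0\ =\ \sum_i\partial_j(g_i)\,\omega_i(\delta)+\sum_ig_i\,\omega_i\big([\partial_j,\delta]\big)\ =\ \sum_i\partial_j(g_i)\,\omega_i(\delta).$$
This holds for all $\delta$, so $\sum_i\partial_j(g_i)\omega_i=0$. As $\partial_j(g_1)=0$, the minimality of $m$ gives $\partial_j(g_i)=0$ for all $i$, $j$. Hence all $g_i$ are real, a contradiction.
\end{proof}

\begin{cor}\label{cor:basis}
Let $(\omega_\lambda)$ be a basis of $\Theta_{\cS}$ over $\R$. Then $da_1,\dots,da_n$ and the $\omega_\lambda$ together form a basis of $\Omega_{\cS}$ over $L$.
\end{cor}
\begin{proof}
An $L$-linear map $\Omega_{\cS}\to L$ vanishing on these elements is evaluation at some $\delta\in\Der_{\cS}\subseteq\Der_{\cR}$ with $\delta(a)=0$ and $\alpha_\delta=0$, so it is zero by Lemma~\ref{lem:unique}. Hence they span $\Omega_{\cS}$. Given an $L$-linear relation among them, evaluation at $\partial_j$ shows that the coefficient of $da_j$ is zero. The other coefficients are then zero by Lemma~\ref{lem:ax}.
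\end{proof}

\subsection*{The Galois correspondence}
An {\it $\cS$-relation\/} is a pair $(c,x)\in\R^p\times L^p$, for some $p$, such that $\sum_ic_i\theta(x_i)=0$ in $\Omega_{\cS}$, that is,
$$c_1\alpha_\delta(x_1)+\cdots+c_p\alpha_\delta(x_p)\ =\ 0\qquad\text{for all }\delta\in\Der_{\cS}.$$
A map $\alpha\colon L\to\R$ {\it respects\/} $(c,x)$ if $\sum_ic_i\alpha(x_i)=0$.

\begin{theorem}\label{thm:galois}
The map $\delta\mapsto\alpha_\delta$ is a bijection from the set of $\cS$-twists onto the set of additive maps $L\to\R$ that respect all $\cS$-relations. Moreover,
$$\cS\gen{a}\ =\ \big\{b\in L:\ \text{$\delta(b)=0$ for every $\cS$-twist $\delta$}\big\}.$$
\end{theorem}
\begin{proof}
The defect of an $\cS$-twist respects all $\cS$-relations, and it determines the twist by Lemma~\ref{lem:unique}. Let $\alpha\colon L\to\R$ respect all $\cS$-relations. Then there is an $\R$-linear map $\Theta_{\cS}\to\R$ sending $\theta(x)$ to $\alpha(x)$ for all $x\in L$. By Corollary~\ref{cor:basis} it extends to an $L$-linear map $\Omega_{\cS}\to L$ that vanishes on $da_1,\dots,da_n$. This extension is evaluation at an $\cS$-twist with defect $\alpha$.

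By Corollary~\ref{cor:span}, every $\cS$-twist vanishes on $\cS\gen{a}$. Let $b\in L\setminus\cS\gen{a}$. By the same corollary, when $db$ is expressed in the basis of Corollary~\ref{cor:basis}, some $\omega_\lambda$ has a nonzero coefficient. The corresponding coordinate function $\Omega_{\cS}\to L$ vanishes on $da_1,\dots,da_n$ and is real-valued on $\Theta_{\cS}$. So it is evaluation at an $\cS$-twist $\delta$, and $\delta(b)\neq0$.
\end{proof}

\begin{cor}\label{cor:compare}
If $\cB\subseteq\cS$ and every $\cS$-relation is a $\cB$-relation, then $\cS\gen{a}=\cB\gen{a}$.
\end{cor}
\begin{proof}
Let $\delta$ be a $\cB$-twist. Then $\alpha_\delta$ respects all $\cS$-relations, so $\alpha_\delta=\alpha_\varepsilon$ for some $\cS$-twist $\varepsilon$. Lemma~\ref{lem:unique} gives $\delta=\varepsilon$, and so $\delta$ vanishes on $\cS\gen{a}$. Theorem~\ref{thm:galois} for $\cB$ now gives $\cS\gen{a}\subseteq\cB\gen{a}$. The other inclusion is trivial.
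\end{proof}

\section{Relations}\label{sec:rel}

\noindent
Here we show that for polynomially bounded $\cS$, the $\cS$-relations are accounted for by the basic functions in $\cS$. Fix $c\in\R^p$. Let $G$ be the product $\R\times(\R^{>})^p$ of the additive group $\R$ and $p$ copies of the multiplicative group $\R^{>}$. We write $G$ multiplicatively and denote its coordinates by $v,y_1,\dots,y_p$. The group operation of $G$ is semialgebraic, and
$$E\ \colon\ \R^p\to G,\qquad E(x)\ :=\ (c\cdot x,\ex^{x_1},\dots,\ex^{x_p})$$
is an injective group morphism. For $h\in\R^p$ we have the morphism
$$\gamma_h\ \colon\ \R^{>}\to G,\qquad\gamma_h(s)\ :=\ E\big((\log s)h\big)\ =\ \big((c\cdot h)\log s,\ s^{h_1},\dots,s^{h_p}\big).$$

\subsection*{Relations and integral manifolds}
The first step is to pass from $L$ to $\R$.

\begin{lemma}\label{lem:geom}
Let $x\in L^p$. Then $(c,x)$ is an $\cS$-relation iff there are a connected open set $U\subseteq\R^m$, for some $m$, and a $C^1$-map $\Phi\colon U\to\R^p$ such that $E\circ\Phi$ is $\cS$-definable and $x\in\Phi(U)_L$.
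\end{lemma}

\noindent
Note that such a map $\Phi$ is $\cE$-definable, so $\Phi(U)_L$ makes sense.

\begin{proof}
Consider any $\cS$-definable $C^1$-map $\varphi=(v,y)\colon U\to G$ on an open set $U\subseteq\R^m$, and $u\in U_L$ with $\varphi(u)=E(x)$. The functions
$$g_j\ :=\ D_j(c\cdot\log y-v)\ =\ \sum_ic_i\frac{D_jy_i}{y_i}-D_jv\qquad(j=1,\dots,m)$$
on $U$ are $\cS$-definable, and by \eqref{eq:chain} we have in $\Omega_{\cS}$:
\begin{equation}\label{eq:pullback}
\sum_ic_i\theta(x_i)\ =\ \sum_ic_i\frac{d(\ex^{x_i})}{\ex^{x_i}}-d(c\cdot x)\ =\ \sum_jg_j(u)\,du_j.
\end{equation}
If $\Phi$ is as in the lemma, take $\varphi:=E\circ\Phi$ and $u\in U_L$ with $\Phi(u)=x$. Then all $g_j$ are zero, so $(c,x)$ is an $\cS$-relation.

Conversely, let $(c,x)$ be an $\cS$-relation, and take for $\varphi$, $u$ an $\cS$-parametrization of $E(x)$. The $du_j$ are linearly independent, so $g_j(u)=0$ for all $j$ by \eqref{eq:pullback}. Shrink the cell $U$ so that all $g_j$ vanish on it. Then $c\cdot\log y-v$ is constant on $U$, and the constant is $0$, because that is its value at $u$. Hence $\varphi=E\circ\Phi$ for $\Phi:=\log y$, and $\Phi(u)=x$.
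\end{proof}

\noindent
{\it In the next two lemmas $U\subseteq\R^m$ is nonempty, open, and connected, and $\Phi\colon U\to\R^p$ is a $C^1$-map such that $\varphi=(v,y):=E\circ\Phi$ is $\cS$-definable.} We fix $u_0\in U$ and let $\fm\subseteq\R^p$ be the linear span of the set $W:=\Phi(U)-\Phi(u_0)$.

\subsection*{The local subgroup generated by $\varphi$}
Multiplying pieces of $\varphi(U)$ together gives definable arcs of one-parameter subgroups:

\begin{lemma}\label{lem:local}
The space $\fm$ has a basis consisting of vectors $h$ such that the restriction of $\gamma_h$ to some neighborhood of $1$ is $\cS$-definable.
\end{lemma}
\begin{proof}
Let $d:=\dim\fm$; we can assume $d\geq 1$. The images of the linear maps $D\Phi(u)$ for $u\in U$ lie in $\fm$. They span $\fm$: a linear form vanishing on all of them is constant on $\Phi(U)$, since $U$ is connected, and so it vanishes on $\fm$. Take points $u_1,\dots,u_d\in U$ and vectors $w_1,\dots,w_d\in\R^m$ such that the $D\Phi(u_i)w_i$ form a basis of $\fm$. For small $\varepsilon>0$, the $C^1$-map
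$$t\ \mapsto\ \sum_{i=1}^d\big(\Phi(u_i+t_iw_i)-\Phi(u_i)\big)\ \colon\ (-\varepsilon,\varepsilon)^d\to\fm$$
has invertible derivative at $0$, so its image $N$ is a neighborhood of $0$ in $\fm$. The set
$$E(N)\ =\ \Big\{\prod_{i=1}^d\varphi(u_i+t_iw_i)\,\varphi(u_i)^{-1}:\ t\in(-\varepsilon,\varepsilon)^d\Big\}$$
is $\cS$-definable. Choose $d$ of the coordinates of $\R^p$ that restrict to a coordinate system on $\fm$. For simplicity of notation, assume these are the first $d$. For $i=1,\dots,d$, let $h^{(i)}\in\fm$ be the vector whose first $d$ coordinates are all $0$ except for the $i$th, which is $1$. These vectors form a basis of $\fm$. For $s$ near $1$, the point $\gamma_{h^{(i)}}(s)$ is the unique point of $E(N)$ with $y_i=s$ and $y_j=1$ for all $j\leq d$ with $j\neq i$. So $\gamma_{h^{(i)}}$ is $\cS$-definable near $1$.
\end{proof}

\subsection*{Behavior at infinity}
{\it In the rest of this section $\cS$ is polynomially bounded, with field of exponents $K$.} Let $\fn\subseteq\fm$ be the real linear span of
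$$\{w\in\fm\cap K^p:\ c\cdot w=0\}.$$

\begin{lemma}\label{lem:infinity}
There is a bounded set $M\subseteq\fm$ such that $W\subseteq\fn+M$.
\end{lemma}
\begin{proof}
Since $\fn$ is spanned by vectors in $K^p$, it is the common kernel of finitely many linear forms $x\mapsto\lambda\cdot x$ with $\lambda\in K^p$. It suffices to show that every such form vanishing on $\fn$ is bounded from above on $\Phi(U)$. Applying this to $\pm\lambda$ then shows that $W$ has bounded image in $\fm/\fn$.

Suppose $\lambda\in K^p$ gives a counterexample. The function $\exp(\lambda\cdot\Phi)=\prod_iy_i^{\lambda_i}$ on~$U$ is $\cS$-definable and unbounded. Definable choice gives an $\cS$-definable map $u\colon[1,\infty)\to U$ such that $\lambda\cdot\Phi\big(u(t)\big)\geq\log t$ for all $t$. By Proposition~\ref{prop:miller} we have $y_i\big(u(t)\big)\sim C_it^{w_i}$ with $C_i>0$ and $w=(w_1,\dots,w_p)\in K^p$. Thus
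$$\Phi\big(u(t)\big)\ =\ (\log t)\,w+O(1)\qquad(t\to+\infty).$$
Dividing by $\log t$ and passing to the limit gives $w\in\fm$ and $\lambda\cdot w\geq1$. Moreover, the function
$$v\big(u(t)\big)\ =\ c\cdot\Phi\big(u(t)\big)\ =\ (c\cdot w)\log t+O(1)$$
is $\cS$-definable, so $c\cdot w=0$ by Proposition~\ref{prop:miller}. Hence $w\in\fn$, and so $\lambda\cdot w=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:relations}
Suppose $\cB\subseteq\cS$ and every basic function that is $\cS$-definable is $\cB$-definable. Then every $\cS$-relation is a $\cB$-relation.
\end{prop}
\begin{proof}
Let $(c,x)$ be an $\cS$-relation. Take $\Phi\colon U\to\R^p$ as in Lemma~\ref{lem:geom}, and let $\varphi$, $u_0$, $\fm$, $\fn$ be as above. Take a basis $h^{(1)},\dots,h^{(d)}$ of $\fm$ as in Lemma~\ref{lem:local}, and let $h$ be one of these vectors. The functions $s^{h_1},\dots,s^{h_p}$ and $(c\cdot h)\log s$ are $\cS$-definable near $s=1$. By Lemma~\ref{lem:spread}, the basic functions $x^{h_i}|_{[1,2]}$ are $\cS$-definable, and so is $\rexp$ if $c\cdot h\neq0$. These functions are then $\cB$-definable. By Lemma~\ref{lem:spread} again, $\gamma_h$ is $\cB$-definable on each compact subinterval of $\R^{>}$.

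Next take a basis $w^{(1)},\dots,w^{(e)}$ of $\fn$ consisting of vectors $w\in K^p$ with $c\cdot w=0$. For such $w$ the map $\gamma_w(t)=(0,t^{w_1},\dots,t^{w_p})$ is $\cB$-definable on all of $\R^{>}$.

For real $T>1$, put $V:=(1/T,T)^d\times(\R^{>})^e$ and define $\Psi\colon V\to\R^p$ by
$$\Psi(s,t)\ :=\ \Phi(u_0)+\sum_{i=1}^d(\log s_i)\,h^{(i)}+\sum_{j=1}^e(\log t_j)\,w^{(j)}.$$
Then the map
$$(E\circ\Psi)(s,t)\ =\ \varphi(u_0)\prod_{i=1}^d\gamma_{h^{(i)}}(s_i)\prod_{j=1}^e\gamma_{w^{(j)}}(t_j)$$
is $\cB$-definable. By Lemma~\ref{lem:infinity} we can choose $T$ so large that $\Phi(U)\subseteq\Psi(V)$. Then $x\in\Psi(V)_L$, so $(c,x)$ is a $\cB$-relation by Lemma~\ref{lem:geom} applied to $\cB$.
\end{proof}

\section{Proof of Theorem A}\label{sec:main}

\noindent
In view of Proposition~\ref{prop:adm}, Theorem~A is a special case of the following.

\begin{theorem}\label{thm:main}
Let $\cR$ be admissible and $\cR\subseteq\cS\subseteq(\cR,\exp)$. Then $\cS$ is generated over $\cR$ by the basic functions that are $\cS$-definable.
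\end{theorem}
\begin{proof}
Put $\cE:=(\cR,\exp)$, and let $\cB\subseteq\cS$ be the structure generated over $\cR$ by these basic functions. If $\exp$ is $\cS$-definable, then $\cB=\cS=\cE$. Otherwise $\cS$ is polynomially bounded, by Proposition~\ref{prop:miller}. Let $a$ be any finite $\cE$-independent tuple in an elementary extension of $\cE$, and $L:=\cE\gen{a}$. By Proposition~\ref{prop:relations} every $\cS$-relation is a $\cB$-relation, so $\cS\gen{a}=\cB\gen{a}$ by Corollary~\ref{cor:compare}. Now Lemma~\ref{lem:criterion} gives $\cS=\cB$.
\end{proof}

\noindent
We do not know whether the conclusion of Theorem~\ref{thm:main} holds for every o-minimal~$\cR$. The proof would go through for any $\cR$ such that $(\cR,\exp)$ is o-minimal and the statement of Lemma~\ref{lem:unique} holds for all $a$.

\section{Some Lattices of Structures}\label{sec:lattices}

\noindent
We now derive the corollaries from the Introduction, and then determine the twists of $\R_{\an}^K$. By Miller \cite{M94b}, $\R_{\an}^K$ is polynomially bounded with field of exponents $K$, for each subfield $K$ of $\R$. In particular, this holds for $\R_{\an}=\R_{\an}^{\Q}$.

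\subsection*{Structures above $\R_{\an}$}
Let $\R_{\an}\subseteq\cS\subsetneq\R_{\an,\exp}$, and let $K$ be the field of exponents of $\cS$. Then $\exp$ is not $\cS$-definable, and the functions $\rexp$ and $x^r|_{[1,2]}$ are already definable in $\R_{\an}$. So Theorem~A gives $\cS=\R_{\an}^K$. Conversely, each $\R_{\an}^K$ is contained in $\R_{\an,\exp}$, and properly so because it is polynomially bounded. Applying this to $\cS=(\R_{\an},X)$ gives the second statement of Corollary~B. \qed

\subsection*{Structures below $\R_{\exp}$}
Let $\cS\subsetneq\R_{\exp}$. Let $K$ be its field of exponents, and let $k\supseteq K$ be the field of $r\in\R$ such that $x^r|_{[1,2]}$ is $\cS$-definable. By Theorem~A we have $\cS=\R_{\rexp}^K$ if $\rexp$ is $\cS$-definable, and $\cS=\R^{k,K}$ if not.

Conversely, $\R^{k,K}$ and $\R_{\rexp}^K$ are contained in both $\R_{\exp}$ and $\R_{\an}^K$. So they are polynomially bounded with field of exponents $K$, and hence properly contained in $\R_{\exp}$. To tell them apart we use a theorem of Bianconi \cite{Bia}: if $r\notin\Q(r_1,\dots,r_m)$, then no restriction of $x^r$ to a nondegenerate interval is definable in $(\Rbar,x^{r_1},\dots,x^{r_m})$. Any set in $\R^{k,K}$ is definable in such a structure with $r_1,\dots,r_m\in k$. Hence $x^r|_{[1,2]}$ is definable in $\R^{k,K}$ only if $r\in k$. Also $\rexp$ is not definable in $\R^{k,K}$, since otherwise finitely many power functions would define all $x^r|_{[1,2]}$, whereas the field $\R$ is not finitely generated. This proves Corollary~C. \qed

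\medskip\noindent
Let $\cP$ and $K$ be as in Corollary~D. The intersection $\cP\cap\R_{\exp}$ is a structure in which $\exp$ is not definable, and its field of exponents is $K$. So all its basic functions are definable in $\R_{\rexp}^K$, and Theorem~A gives $\cP\cap\R_{\exp}\subseteq\R_{\rexp}^K$. The remaining assertions follow by taking $\cP\subseteq\R_{\exp}$ and $\cP=\R_{\an}$, respectively. This proves Corollary~D. \qed

\subsection*{The twists of $\R_{\an}^K$}
Let $\cR$, $\cE$, $a$, $L$ be as in Section~\ref{sec:torus}, and let $\cO$ be the convex hull of $\R$ in $L$.

\begin{prop}\label{prop:torus}
Let $\cR\subseteq\cS\subseteq\cE$, where $\cS$ is polynomially bounded with field of exponents $K$ and $\rexp$ is $\cS$-definable. Then the defects of the $\cS$-twists are exactly the $K$-linear maps $L\to\R$ that vanish on $\cO$.
\end{prop}
\begin{proof}
Let $\delta$ be an $\cS$-twist. The restriction of $\exp$ to any bounded interval is $\cS$-definable, so $\alpha_\delta$ vanishes on $\cO$. For $r\in K$ and $x\in L$, applying \eqref{eq:chain} to the power function with exponent $r$ gives $\delta(\ex^{rx})/\ex^{rx}=r\,\delta(\ex^x)/\ex^x$. So $\alpha_\delta$ is $K$-linear.

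Conversely, let $\alpha\colon L\to\R$ be $K$-linear with $\alpha(\cO)=\{0\}$, and let $(c,x)$ be an $\cS$-relation. By Lemmas~\ref{lem:geom} and~\ref{lem:infinity} we have $x\in\sum_jt_jw^{(j)}+\cO^p$ for finitely many $t_j\in L$ and $w^{(j)}\in K^p$ with $c\cdot w^{(j)}=0$. Hence
$$\sum_ic_i\alpha(x_i)\ =\ \sum_j\big(c\cdot w^{(j)}\big)\,\alpha(t_j)\ =\ 0.$$
So $\alpha$ is the defect of an $\cS$-twist, by Theorem~\ref{thm:galois}.
\end{proof}

\noindent
Take $\cR=\R_{\an}$. Then every additive map $L\to\R$ vanishing on $\cO$ is the defect of a unique $\R_{\an}$-twist, which is the infinitesimal counterpart of \cite[Theorem~A]{ADH}. The $\R_{\an}^K$-twists are those with $K$-linear defect, and so they correspond to the $K$-power preserving automorphisms of \cite[Section~6]{ADH}. By Corollary~B and Theorem~\ref{thm:galois}, the fixed fields of these families of twists are the definable closures of $a$ in all the proper reducts of $\R_{\an,\exp}$ that contain $\R_{\an}$.

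\end{document}
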